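\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{remark}
\newtheorem*{remark}{\bf Remark}
\newtheorem{pbm}{\bf Problem}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\Qb{\overline{\mathbb Q}}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\om{\omega}
\def\eps{\varepsilon}
\def\hh{\hat{h}}
\def\bA{\overline{A}}
\def\bB{\overline{B}}
\def\bH{\overline{H}}
\def\bL{\overline{L}}
\def\bO{\overline{\mathcal{O}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Rate of equidistribution of small points]{Rate of equidistribution of small points\\ on quasi-projective varieties}
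\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Galois orbits of points of small canonical height in any non-degenerate family of polarized endomorphisms equidistribute with a power rate, in every dimension and at every place. This applies to abelian schemes and to postcritically finite maps in the moduli space of rational maps.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X\subset\PP^M$ be an integral projective variety of dimension $n\ge1$ over $\Q$. It need not be geometrically irreducible, so that varieties over number fields are included. By a hypersurface of $X$ we mean a closed subset of pure codimension one which is defined over $\Q$. We write $X_\infty=X(\C)$, and $X_p$ for the Berkovich analytification of $X$ over $\Q_p$. For each place $v$ of $\Q$, the uniform distribution on the Galois orbit of a point $x\in X(\Qb)$ gives a probability measure $\delta_{x,v}$ on $X_v$.

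Fix a dense Zariski open subset $U\subset X$, an algebraic family $(f_x)_{x\in U}$ of endomorphisms of $\PP^N$ of degree $q\ge2$, and a marked point $a\colon U\to\PP^N$, all defined over $\Q$. Set $a_m(x)=f_x^m(a(x))$. If $h$ is the Weil height and $\om_{FS}$ the Fubini--Study form, the limits
$$
\hh(x)=\lim_{m\to\infty}q^{-m}\,h(a_m(x)),\qquad T=\lim_{m\to\infty}q^{-m}\,a_m^*\om_{FS}
$$
define the canonical height $\hh\ge0$ on $U(\Qb)$, see \cite{CS}, and a positive closed current with locally H\"older potentials on $U(\C)$, see \cite{BB}. The pair $(f,a)$ is \emph{non-degenerate} when $T^n\neq0$. In that case the normalized top powers of the curvature of $a_m^*\cO(1)$ converge at each place $v$ to a probability measure $\mu_v$ on $X_v$, and $\mu_\infty$ is proportional to $T^n$.

By Fakhruddin's embedding theorem \cite{Fa}, applied over the function field of $U$, any subvariety $U$ of the total space of a family of polarized endomorphisms gives rise to such a pair, once $U$ is shrunk and the polarization is replaced by a multiple. For a subvariety of an abelian scheme, $\hh$ is the N\'eron--Tate height and $T$ is the Betti form.

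Suppose that $(f,a)$ is non-degenerate, that $\hh(x_j)\to0$, and that each hypersurface contains only finitely many of the points $x_j$. Then $\delta_{x_j,v}\to\mu_v$. This is due to K\"uhne \cite{Ku} for abelian schemes and $v=\infty$, and to Yuan--Zhang \cite{YZ} and Gauthier \cite{Ga} in general. It extends the theorems of Szpiro--Ullmo--Zhang \cite{SUZ}, Chambert-Loir \cite{CL} and Yuan \cite{Yu} on projective varieties. None of these statements comes with an error term, which leads to the next question.

\begin{pbm}\label{pbm}
Is the discrepancy between $\delta_{x,v}$ and $\mu_v$ bounded by $\eps$ plus a power of $\hh(x)$, outside a hypersurface whose degree is polynomial in $1/\eps$?
\end{pbm}

On the projective line the answer is given by the estimate of Favre and Rivera-Letelier \cite{FRL}, which holds at all places for heights with H\"older continuous potentials. The standard height on a torus of any dimension is treated in \cite{DNS,BM}. The closest result to ours is due to Yap \cite{Yap}, who made Yuan's theorem quantitative at archimedean places for a single polarized endomorphism of a smooth projective variety. In moduli spaces, Gauthier, Okuyama and Vigny \cite{GOV} obtained a rate for the set of all centers of hyperbolic components of given periods, but their method does not separate the Galois orbits inside this set.

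To our knowledge Problem~\ref{pbm} has remained open for general families. The difficulty is that $\hh$ need not come from a line bundle on any compactification of $U$. One has to work on the graphs of the maps $a_m$, whose singularities are not controlled as $m$ grows.

\medskip

We give a positive answer for all non-degenerate pairs. We start with the archimedean place.

\begin{theorem}\label{thm1}
Let $(f,a)$ be non-degenerate. There is a constant $C>0$ with the following property. For any $\mathcal C^2$ function $g$ on $\PP^M(\C)$ and any $\eps\in(0,1]$, there is a hypersurface $Z\subset X$ of degree at most $C\eps^{-(2n+3)}$ such that
$$
\Big|\int g\,d\delta_{x,\infty}-\int g\,d\mu_\infty\Big|\le C\,\|g\|_{\mathcal C^2}\big(\hh(x)^{1/2}+\eps\big)
\qquad\text{for all }x\in U(\Qb)\setminus Z .
$$
\end{theorem}

The test function is not required to vanish near the boundary of $U$. If $\eta(x)$ denotes the least degree of a hypersurface containing $x$, the theorem bounds the left hand side by a constant times
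$$
\|g\|_{\mathcal C^2}\big(\hh(x)^{1/2}+\eta(x)^{-1/(2n+3)}\big)
$$
for \emph{every} $x\in U(\Qb)$. The square root of the height is the same as in \cite{FRL}. We do not expect the exponent $2n+3$ to be optimal.

At a prime $p$ the role of smooth functions is played by model functions. These are the rational multiples of the functions $g_E=\log|\varphi|_p$, where $\varphi$ is a local equation of a Cartier divisor $E$ supported over $p$ on a projective model of $X$ over $\Z$. They are dense in the space of continuous functions on $X_p$, see \cite{Yu}.

\begin{theorem}\label{thm2}
Let $(f,a)$ be non-degenerate and let $g$ be a model function on $X_p$. There is a constant $C_g>0$ such that for any $\eps\in(0,1]$ one has
$$
\Big|\int g\,d\delta_{x,p}-\int g\,d\mu_p\Big|\le C_g\big(\hh(x)^{1/2}+\eps\big)
$$
for all $x\in U(\Qb)$ outside a hypersurface of degree at most $C_g\,\eps^{-(2n+3)}$.
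\end{theorem}

Both proofs follow the variational scheme of \cite{SUZ,Yu}, as does \cite{Yap}: one perturbs the metric by $g$ and finds a small section by Minkowski's theorem. We need neither an arithmetic Hilbert--Samuel formula nor an asymptotic expansion of Bergman kernels. They are replaced by two inequalities, Lemmas~\ref{lem:mean} and~\ref{lem:dim}, whose constants are sharp and do not see the singularities. Both are variants of Chardin's bound on the Hilbert function \cite{Ch}.

\medskip

Our main example is the moduli space $\cM_d$ of rational maps of degree $d\ge2$. It carries the bifurcation measure $\mu_{\rm bif}$ of \cite{BB}, which we normalize to have mass one, and the critical height $h_{\rm crit}$, which is the sum of the canonical heights of the critical points. The latter vanishes exactly at postcritically finite maps. Fix a compactification $\overline{\cM}_d$ in a projective space over $\Q$.

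\begin{corollary}\label{cor:pcf}
There is a constant $C>0$ such that for any $\mathcal C^2$ function $g$ on this projective space and any $\eps\in(0,1]$, one has
$$
\Big|\int g\,d\delta_{x,\infty}-\int g\,d\mu_{\rm bif}\Big|\le C\,\|g\|_{\mathcal C^2}\big(h_{\rm crit}(x)^{1/2}+\eps\big)
$$
for all $x\in\cM_d(\Qb)$ outside a hypersurface of degree at most $C\eps^{-(4d-1)}$.
\end{corollary}

Since a measure with H\"older potentials cannot be well approximated by a small number of atoms, we also get information on the size of Galois orbits.

\begin{corollary}\label{cor:galois}
Let $(f,a)$ be non-degenerate. There is $\kappa>0$ such that for any $D\ge2$, the points $x\in U(\Qb)$ with $[\Q(x):\Q]\le D$ and $\hh(x)\le D^{-\kappa}$ all lie on a single hypersurface of degree at most $D^\kappa$.

Likewise, the postcritically finite maps in $\cM_d(\Qb)$ whose field of moduli has degree at most $D$ lie on a hypersurface of degree at most $D^{\kappa}$, for some $\kappa$ independent of $D$.
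\end{corollary}

\section{Small sections on the graph of an iterate: proof of Theorem~\ref{thm1}}\label{sec:arch}

In this section $C$ stands for a constant which depends only on $X\subset\PP^M$, $f$ and $a$, and may change from line to line. Vectors are given the euclidean norm at infinity and the sup norm at finite places. This fixes the height $h$ and the metrics on $\cO(1)$. We write $\om_1,\om_2$ for the Fubini--Study forms of $\PP^M$ and $\PP^N$, and $dd^c=\frac{i}{\pi}\partial\bar\partial$.

We use intersection numbers of hermitian line bundles on projective birational models of $X$ over $\Z$, see \cite{BGS,Zh}, and we pull bundles back to higher models without changing their names. Such a bundle is nef when its curvature is semipositive and its degree on every integral curve is non-negative. We write $\bL\le\bL'$ when $\bL'-\bL$ has a non-zero section of sup norm at most $1$. In that case
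\begin{equation}\label{eq:mono}
\bL\cdot\bL_1\cdots\bL_n\le\bL'\cdot\bL_1\cdots\bL_n\qquad\text{for all nef }\bL_1,\dots,\bL_n .
\end{equation}
The trivial bundle with the metric $\|1\|=e^{-g}$ is denoted by $\bO_g$. Products of $n$ bundles written without a bar are degrees on the generic fiber.

\medskip

We first compare $\hh$ and $\mu_v$ with their approximations of level $m$. The estimates in this step are standard, compare \cite{CS,GV,YZ}, and we include the proofs in order to keep track of the error terms.

Write $f_x=[R_0(x,\cdot):\dots:R_N(x,\cdot)]$, where the $R_j(x,y)$ are forms of bidegree $(e,q)$ with integer coefficients, and represent $a$ by a tuple $F_0$ of integral forms in $x$. Then $a_m$ is represented by the tuple $F_m=R(x,F_{m-1})$, whose degree is at most $Cq^m$. Let $\rho(x)$ be the resultant of $R(x,\cdot)$, and let $r$ be its degree. Removing a fixed hypersurface, we may assume that $\rho$ and $F_0$ do not vanish on $U$. For $l$ large, each $\rho\,y_i^l$ belongs to the ideal of $\Z[x,y]$ generated by the $R_j$. Hence at every place $v$
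\begin{equation}\label{eq:res}
\frac1{c_v}\,\frac{|\rho(x)|_v}{\|x\|_v^r}\le\frac{\|R(x,y)\|_v}{\|x\|_v^e\,\|y\|_v^q}\le c_v ,
\end{equation}
with $c_v=1$ if $v$ is finite. The product formula gives $|h(a_{m+1}(x))-q\,h(a_m(x))|\le C(1+h(x))$, and by summation
\begin{equation}\label{eq:CS}
|h(a_m(x))-q^m\hh(x)|\le C(1+h(x))\qquad\text{for all }x\in U(\Qb),\ m\ge0 .
\end{equation}

Let $\bA$ be the hermitian line bundle induced by $\cO(1)$ on the closure of $X$ in $\PP^M_\Z$. Let $\bH_m$ be the pull-back of $\cO(1)$ by $a_m$, on a model where $a_m$ extends to a morphism to $\PP^N_\Z$. These bundles are nef. The base ideal of the forms $R_j$ defines a section of $q\bH_m+e\bA-\bH_{m+1}$. This section divides $\rho$, and its norm is the middle term of \eqref{eq:res} at $y=a_m(x)$. The same remark applies to $F_0$. So for a large integer $c$, the nef bundle $\bB=c\bA+\bO_c$ satisfies $\bH_0\le\bB$ and
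\begin{equation}\label{eq:B}
\pm(\bH_{m+1}-q\bH_m)\le\bB,\qquad\text{whence}\quad\bH_m\le2q^m\bB\quad\text{for all }m .
\end{equation}
On the generic fiber this yields
\begin{equation}\label{eq:mixed}
H_m^{n-i}\cdot A^i\le Cq^{m(n-i)},\qquad 0\le i\le n .
\end{equation}

Let $\nu_{m,v}$ be the image on $X_v$ of the measure $q^{-mn}c_1(\bH_m)^n_v$, taken in the sense of \cite{CL} when $v$ is finite. Its mass is $q^{-mn}H_m^n$. We call a real function $g$ on $\PP^M(\C)$ \emph{admissible} if it is smooth, invariant under complex conjugation, and satisfies $|g|\le1$ and $-\om_1\le dd^cg\le\om_1$.

\begin{lemma}\label{lem:measure}
The measures $\nu_{m,v}$ converge to a measure $\nu_v$ which gives no mass to hypersurfaces. For any admissible $g$ we have
$$
\Big|\int g\,d\nu_{m,\infty}-\int g\,d\nu_\infty\Big|\le Cq^{-m}.
$$
The same bound holds at a prime $p$ for any model function $g$, with a constant depending on $g$.
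\end{lemma}

\begin{proof}
If $g$ is admissible, then $\int g\,d\nu_{m,\infty}=q^{-mn}\,\bO_g\cdot\bH_m^n$, and $\bO_g$ is the difference of the nef bundles $\bA+\bO_{1+g}$ and $\bA+\bO_1$. Let $\bL$ be one of these two. By \eqref{eq:mono} and \eqref{eq:B},
$$
\big|\bL\cdot\big(\bH_{m+1}^n-(q\bH_m)^n\big)\big|
\le\sum_{i=0}^{n-1}\bL\cdot\bB\cdot\bH_{m+1}^i\cdot(q\bH_m)^{n-1-i}
\le n\,(2q^{m+1})^{n-1}\,\bL\cdot\bB^n ,
$$
and $\bL\cdot\bB^n\le C$. Dividing by $q^{(m+1)n}$ and summing over $m$, we see that $\int g\,d\nu_{m,\infty}$ converges at the stated rate. The argument is the same for a model function, because the bundle attached to a vertical divisor is a difference of two nef hermitian bundles. The measures $\nu_{m,v}$ have bounded mass, and they are invariant under conjugation when $v=\infty$. They therefore converge, by density of the test functions.

Let $P$ be an integral form which does not vanish identically on $X$, viewed as a section of $(\deg P)\bA$. Then $(\deg P)\,\bA\cdot\bH_m^n$ is the sum of the $\bH_m$-height of the horizontal part of $\dv P$, which is non-negative, and of the terms $-q^{mn}\int\log\|P\|_v\,d\nu_{m,v}$. These terms are non-negative at finite places and bounded below by $-O(q^{mn})$ at infinity. As $\bA\cdot\bH_m^n\le Cq^{mn}$, each integral $\int\log\|P\|_v\,d\nu_{m,v}$ is bounded below independently of $m$. By semicontinuity $\log\|P\|_v$ is $\nu_v$-integrable, so $\nu_v(\{P=0\})=0$.
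\end{proof}

By \eqref{eq:res} the potentials of $q^{-m}a_m^*\om_2$ converge locally uniformly on $U(\C)$, so that $\nu_\infty$ is the extension of $T^n$ by zero. Non-degeneracy thus means that the common mass $V$ of the measures $\nu_v$ is positive, and $\mu_v=\nu_v/V$. Taking $g=1$, we may fix $m_0$ with $q^{m_0}\ge16$ such that
\begin{equation}\label{eq:vol}
H_m^n\ge\tfrac12Vq^{mn}\qquad\text{for all }m\ge m_0 .
\end{equation}
For such $m$ we let $\mu_{m,v}$ be the probability measure proportional to $\nu_{m,v}$. The bounds of Lemma~\ref{lem:measure} then hold for $\mu_{m,v}-\mu_v$ as well.

The next statement is a form of the height inequality of \cite{DGH,YZ}.

\begin{lemma}\label{lem:height}
There is a hypersurface $Z_0\supset X\setminus U$ such that for all $m$ and all $x\in X(\Qb)\setminus Z_0$,
$$
h(x)+h(a_m(x))\le C\big(1+q^m\hh(x)\big).
$$
\end{lemma}

\begin{proof}
Siu's inequality \cite[Theorem 2.2.15]{La} says that $H_m-jA$ is big as soon as $H_m^n>nj\,H_m^{n-1}\cdot A$. By \eqref{eq:mixed} and \eqref{eq:vol}, for any given $j$ this holds when $m$ is large. Take $j$ larger than the constant in \eqref{eq:CS} and fix one such $m$. Outside a hypersurface we have $h(a_m(x))\ge j\,h(x)-O(1)$, so \eqref{eq:CS} gives $h(x)\le C(1+\hh(x))$ there. A second use of \eqref{eq:CS}, now for arbitrary $m$, ends the proof.
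\end{proof}

We now fix $m\ge m_0$ and an integer $b$, and we set
$$
Q=q^m,\qquad 2\le b\le Q/2,\qquad t=b/Q .
$$
Let $\Gamma\subset\PP^M\times\PP^N$ be the closure of the graph of $a_m$, and write $H=H_m$. The degree of $\Gamma$ in the Segre embedding is $\Delta=(A+H)^n$. We put
$$
k=\lceil\Delta/t\rceil\le CQ^n/t,\qquad\lambda=k(b-1).
$$
For a form $s$ of bidegree $(k,k)$ we write $\|s\|_v=|s(x,y)|_v\,\|x\|_v^{-k}\|y\|_v^{-k}$. The theorem will be deduced from the following construction.

\begin{proposition}\label{pro:small}
For any admissible $g$ there is a form $s$ of bidegree $(k,k)$ with integer coefficients, not identically zero on $\Gamma$, such that
$$
\log\|s\|_\infty\le\lambda\Big(g-\int g\,d\mu_\infty+Ct\Big)+C\log k\qquad\text{on }\Gamma(\C).
$$
\end{proposition}

Its proof rests on a mean value inequality which is uniform over all subvarieties.

\begin{lemma}\label{lem:mean}
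Let $W$ be a closed complex submanifold of a projective space with Fubini--Study form $\om$, and let $Y\subset W$ be a reduced subvariety of pure dimension $n$. If $w$ is a $k\om$-plurisubharmonic function on $W$ such that $e^w$ is continuous, then
$$
\sup_Y e^{2w}\le\binom{k+n}{n}\int_Ye^{2w}\,\om^n .
$$
\end{lemma}

\begin{proof}
After a unitary change of coordinates, a given point of $Y$ is the origin of the standard affine chart, with coordinates $z$. On the part of $W$ lying in this chart, the function $\phi=e^{2w}(1+|z|^2)^k$ is non-negative and plurisubharmonic. Put $\tau=\log|z|$ and $\chi(\tau)=\frac12\log(1+e^{2\tau})$. Away from the origin $\om=\chi'\,dd^c\tau+\chi''\,d\tau\wedge d^c\tau$, hence
$$
\om^n\ge n\,(\chi')^{n-1}\chi''\;d\tau\wedge d^c\tau\wedge(dd^c\tau)^{n-1}.
$$
The Lelong--Jensen formula on complex spaces \cite[\S3]{De} reads, for almost every $c$,
$$
\int_{Y\cap\{\tau=c\}}\phi\,d^c\tau\wedge(dd^c\tau)^{n-1}
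=\int_{Y\cap\{\tau<c\}}\phi\,(dd^c\tau)^n+\int_{-\infty}^c dc'\int_{Y\cap\{\tau<c'\}}dd^c\phi\wedge(dd^c\tau)^{n-1}.
$$
The right hand side is at least $\phi(0)$, since the mass of $(dd^c\tau)^n$ at the origin is the multiplicity of $Y$. In the variable $\theta=\chi'(\tau)=|z|^2/(1+|z|^2)$ we have $e^{2w}=(1-\theta)^k\phi$, and therefore
$$
\int_Ye^{2w}\,\om^n\ge\phi(0)\int_0^1(1-\theta)^k\,n\theta^{n-1}\,d\theta=e^{2w(0)}\binom{k+n}{n}^{-1}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:small}]
Let $S$ be the space of restrictions to $\Gamma$ of complex forms of bidegree $(k,k)$, and let $\ell=\dim S$. Choose a basis $s_1,\dots,s_\ell$ of $S$ made of monomials, and let $\Lambda=\bigopl​us\Z s_i$.

We first estimate $\ell$ from below by a classical argument, see \cite{So}. A general linear projection maps the Segre image of $\Gamma$ birationally onto a hypersurface of degree $\Delta$ in $\PP^{n+1}$. Forms of degree $k$ on this hypersurface inject into $S$, so
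$$
\ell\ge\sum_{i=0}^{\Delta-1}\binom{k-i+n}{n}\ge\Delta\Big(1-\frac\Delta k\Big)^n\binom{k+n}{n}.
$$
Note that $\Delta\ge H^n$ and $\Delta/k\le t\le1/2$. Set $\Omega=H+bA$. Expanding $\Omega^n$ and using \eqref{eq:mixed} and \eqref{eq:vol}, we obtain the two inequalities
\begin{equation}\label{eq:rank}
\frac1\ell\binom{k+n}{n}\le\frac{1+Ct}{H^n},\qquad\Omega^n\le(1+Ct)\,H^n .
\end{equation}
Since $\ell\le\binom{k+M}{M}\binom{k+N}{N}$ and $H^n\le k$, the logarithms of $\ell$, $\binom{k+n}{n}$ and $\Omega^n$ are at most $C\log k$.

Let $\sigma$ be the measure $(b\om_1+\om_2)^n$ on $\Gamma(\C)$, whose mass is $\Omega^n$. For $0\le u\le\lambda$ we endow $S$ with the hermitian norm
$$
|s|_u^2=\int_{\Gamma(\C)}\|s\|_\infty^2\,e^{-2ug}\,d\sigma .
$$
The form $b\om_1+\om_2$ is the pull-back of the Fubini--Study form under a Segre--Veronese embedding of $\PP^M\times\PP^N$, and
$$
dd^c(\log\|s\|_\infty-ug)\ge-k(\om_1+\om_2)-u\,\om_1\ge-k(b\om_1+\om_2).
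$$
Lemma~\ref{lem:mean} thus gives
\begin{equation}\label{eq:sup}
\sup_{\Gamma(\C)}\|s\|_\infty^2\,e^{-2ug}\le\binom{k+n}{n}|s|_u^2\qquad\text{for all }s\in S .
\end{equation}

Let $\cG_u$ be the Gram matrix of the $s_i$ for $|\cdot|_u$, and put $\Phi(u)=\frac1{2\ell}\log\det\cG_u$. This matrix is real, as $\Gamma$ and $g$ are invariant under conjugation. Monomials satisfy $\|s_i\|_\infty\le1$, so Hadamard's inequality gives
\begin{equation}\label{eq:zero}
\Phi(0)\le\tfrac12\log\Omega^n\le C\log k .
\end{equation}
By Minkowski's theorem, any sublattice $\Lambda'\subset\Lambda$ of finite index contains an element $s\ne0$ with $|s|_u\le\sqrt\ell\,[\Lambda:\Lambda']^{1/\ell}e^{\Phi(u)}$. In view of \eqref{eq:sup}, this element satisfies
\begin{equation}\label{eq:mink}
\log\|s\|_\infty\le ug+\Phi(u)+\frac1\ell\log[\Lambda:\Lambda']+C\log k\qquad\text{on }\Gamma(\C).
\end{equation}

It remains to estimate $\Phi(\lambda)$. As in \cite{BeBo}, we differentiate the determinant and find
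$$
\Phi'(u)=-\int g\,d\beta_u,\qquad\beta_u=\frac1\ell\Big(\sum_{i=1}^\ell\|s_i^u\|_\infty^2\Big)e^{-2ug}\,\sigma ,
$$
where $(s_i^u)$ is an orthonormal basis for $|\cdot|_u$. At each point, the sum in parentheses is the maximum of $\|s\|_\infty^2$ over the unit sphere of $|\cdot|_u$. So \eqref{eq:sup} and \eqref{eq:rank} show that $\beta_u\le(1+Ct)\,\sigma/H^n$. The measure $\om_2^n/H^n$ on $\Gamma(\C)$, whose image on $X(\C)$ is $\mu_{m,\infty}$, obeys the same bound. These two probability measures are dominated by one measure of mass at most $1+Ct$, so their difference has total variation at most $Ct$. Together with Lemma~\ref{lem:measure} and $1/Q\le t$, this gives
$$
\Big|\Phi'(u)+\int g\,d\mu_\infty\Big|\le Ct\qquad\text{for }0\le u\le\lambda .
$$
We integrate from $0$ to $\lambda$, use \eqref{eq:zero}, and apply \eqref{eq:mink} with $u=\lambda$ and $\Lambda'=\Lambda$.
\end{proof}

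\begin{proof}[Proof of Theorem~\ref{thm1}]
Both $\delta_{x,\infty}$ and $\mu_\infty$ are invariant under conjugation. We may thus take $g$ real and symmetrize it. After rescaling $g$ and replacing it by a smooth function at uniform distance less than $\eps$, we may assume that it is admissible.

Let $s$ be given by Proposition~\ref{pro:small}. The form $s(x,F_m(x))$ does not vanish identically on $X$, and its degree is at most $CkQ\le CQ^{n+1}/t$. Pick $x\in X(\Qb)\setminus Z_0$ at which it is non-zero, and let $z=(x,a_m(x))$. The product formula reads
$$
k\big(h(x)+h(a_m(x))\big)+\sum_v\int\log\|s\|_v\,d\delta_{z,v}=0 ,
$$
and $\|s\|_v\le1$ at all finite places. Hence
$$
\lambda\Big(\int g\,d\mu_\infty-\int g\,d\delta_{x,\infty}\Big)\le k\big(h(x)+h(a_m(x))\big)+C\lambda t+C\log k .
$$
We divide by $\lambda\ge kb/2$ and apply Lemma~\ref{lem:height}. If $b\ge Q^{1/2}$ then $1/b\le t$, and we get
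\begin{equation}\label{eq:main}
\int g\,d\mu_\infty-\int g\,d\delta_{x,\infty}\le C\Big(\frac{1+Q\hh(x)}{b}+t\Big)\le C\Big(\frac{\hh(x)}t+t\Big).
\end{equation}

Now take the least $m\ge m_0$ for which $Q\ge\eps^{-2}$, so that $Q\le C\eps^{-2}$, and let $b$ run over the powers of $2$ in $[Q^{1/2},Q/2]$. Let $Z$ be the union of $Z_0$ and of the zero sets of the forms $s(x,F_m(x))$ attached to $g$ and $-g$ and to these values of $b$. Then
$$
\deg Z\le C+C\sum_b\frac{Q^{n+2}}{b}\le CQ^{n+3/2}\le C\eps^{-(2n+3)} .
$$
Let $x\notin Z$. If $\hh(x)\ge1$ there is nothing to prove, since $|g|\le1$. Otherwise one of the values of $t$ lies within a bounded factor of $\hh(x)^{1/2}+Q^{-1/2}$, and \eqref{eq:main} applied to $\pm g$ concludes the proof.
\end{proof}

\section{At a finite place: proof of Theorem~\ref{thm2}}

In this section constants may also depend on $p$ and $g$. The counterpart of Lemma~\ref{lem:mean} is a bound on the dimension of linear systems, which holds in any characteristic.

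\begin{lemma}\label{lem:dim}
Let $Y$ be a normal projective variety of dimension $n$ over a perfect field, and let $\Omega$ be an ample and globally generated line bundle on $Y$. Let $G$ be an effective Weil $\Q$-divisor with $G\cdot\Omega^{n-1}\le k\,\Omega^n$. The space of rational functions whose polar divisor is at most $G$ has dimension at most $\binom{k+n}{n}\,\Omega^n$.
\end{lemma}

\begin{proof}
Over the algebraic closure, $Y$ is a disjoint union of conjugate normal varieties, each of which satisfies the hypothesis. So we may assume that the field is algebraically closed. There is a finite morphism $\pi\colon Y\to\PP^n$ of degree $d=\Omega^n$ with $\pi^*\cO(1)=\Omega$. Choose a closed point $y$, outside the image of $G$, over which $\pi$ is flat. Let $\mathfrak m$ be its maximal ideal. The algebra $\mathcal R=(\pi_*\cO_Y)_y$ is free of rank $d$ over $\cO_{\PP^n,y}$, so $\mathcal R/\mathfrak m^{k+1}\mathcal R$ has dimension $d\binom{k+n}{n}$.

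It suffices to see that our space injects into this quotient. Suppose that $\varphi\ne0$ has polar divisor at most $G$ and lies in $\mathfrak m^{k+1}\mathcal R$. Its norm is a non-zero rational function on $\PP^n$ which belongs to $\mathfrak m^{d(k+1)}$. The polar divisor of the norm is at most $\pi_*G$, so its zero divisor has degree at most $kd$. Such a divisor cannot have multiplicity $d(k+1)$ or more at $y$.
\end{proof}

The statement of Theorem~\ref{thm2} does not depend on the projective embedding of $X$, since degrees with respect to two polarizations are comparable. We multiply $g$ by an integer and choose a sufficiently ample embedding of a model which determines it. We may then assume that $g=g_E$, where $E$ is a Cartier divisor over $p$ on the closure $\cX$ of $X$ in $\PP^M_\Z$, and that $A+E$ and $A-E$ are nef on the fiber of $\cX$ over $p$. These assumptions are symmetric in $\pm g$. They are preserved when a multiple of $\dv p$ is added to $E$, which changes $g$ by a constant. We may therefore suppose in the next statement that $E$ is effective. The numbers $m,Q,b,t,k,\lambda$ are as in Section~\ref{sec:arch}.

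\begin{proposition}\label{pro:smallp}
There is a form $s$ of bidegree $(k,k)$ with integer coefficients, not identically zero on $\Gamma$, such that
$$
\log\|s\|_p\le\lambda g\quad\text{on }\Gamma_p,\qquad
\log\|s\|_\infty\le\lambda\Big(-\int g\,d\mu_p+Ct\Big)+C\log k\quad\text{on }\Gamma(\C).
$$
\end{proposition}

\begin{proof}
We keep the lattice $\Lambda$ of rank $\ell$ introduced above. Let $\widetilde\Gamma$ be the normalization of the closure of $\Gamma$ in $\cX\times\PP^N_\Z$. It is finite over this closure, so $\Omega=H+bA$ is ample and globally generated on $\widetilde\Gamma$. Let $E_i$ be the irreducible components of the fiber over $p$. On $\widetilde\Gamma$ write $E=\sum e_iE_i$, and set $d_i=\Omega^n\cdot E_i$. The definition of the measures in \cite{CL} gives
\begin{equation}\label{eq:CL}
-\int g\,c_1(\overline\Omega)_p^n=\log p\,\sum_ie_id_i .
\end{equation}

For real $u\in[0,\lambda]$ we consider the sublattice of finite index
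$$
\Lambda_u=\{s\in\Lambda:\ \ord_{E_i}s\ge ue_i\ \text{ for all }i\}.
$$
Since $\widetilde\Gamma$ is normal, any $s\in\Lambda_\lambda$ is divisible by $\lambda E$, so that $\log\|s\|_p\le\lambda g$. Our aim is to bound the index of $\Lambda_\lambda$.

The filtration can only jump at those $u$ for which $ue_i$ is an integer for some $i$ with $e_i>0$. For such a pair $(u,i)$, let $S_{u,i}$ be the quotient of $\Lambda_u$ by the subgroup where $\ord_{E_i}s>ue_i$. It is an $\F_p$-vector space, and the graded piece of the filtration at $u$ injects into the direct sum of the corresponding spaces $S_{u,i}$. We claim that
\begin{equation}\label{eq:graded}
\dim S_{u,i}\le\binom{k+n}{n}\,d_i .
\end{equation}
We may assume that some $s_0\in\Lambda_u$ has order exactly $ue_i$ along $E_i$. Then $s\mapsto(s/s_0)|_{E_i}$ embeds $S_{u,i}$ into the function field of the normalization $Y$ of $E_i$. Choose $j\ge1$ such that $ju$ is an integer. For any $s\in\Lambda_u$, the power $s^j$ is a regular section of the line bundle $jk(A+H)-juE$, and the section $s_0^j$ does not vanish identically on $Y$. The polar divisor of $(s/s_0)|_Y$ is thus at most $G=\frac1j\dv(s_0^j|_Y)$. The class
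$$
k\Omega-\big(k(A+H)-uE\big)=(\lambda-u)A+u(A+E)
$$
is nef on $Y$, so $G\cdot\Omega^{n-1}\le kd_i$. Lemma~\ref{lem:dim} now proves \eqref{eq:graded}.

There are $\lambda e_i$ values of $u$ in $[0,\lambda)$ with $ue_i\in\Z$. Summing \eqref{eq:graded} and using \eqref{eq:CL} and \eqref{eq:rank}, we find
$$
\frac1\ell\log[\Lambda:\Lambda_\lambda]\le\frac{\lambda}{\ell}\binom{k+n}{n}\log p\,\sum_ie_id_i
\le\lambda\,\frac{1+Ct}{H^n}\int(-g)\,c_1(\overline\Omega)_p^n .
$$
The measure $c_1(\overline\Omega)_p^n-c_1(\bH_m)_p^n$ is positive, and its mass is at most $Ct\,H^n$ by \eqref{eq:rank}. In view of Lemma~\ref{lem:measure}, the right hand side is at most $\lambda(-\int g\,d\mu_p+Ct)$. We conclude by \eqref{eq:zero} and \eqref{eq:mink}, applied with $u=0$ and $\Lambda'=\Lambda_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Apply the product formula to the form $s$ of Proposition~\ref{pro:smallp}, whose norm is at most $1$ at all places other than $p$ and $\infty$. For $x\notin Z_0$ with $s(x,F_m(x))\ne0$ we get
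$$
\lambda\Big(\int g\,d\mu_p-\int g\,d\delta_{x,p}\Big)\le k\big(h(x)+h(a_m(x))\big)+C\lambda t+C\log k .
$$
This is the inequality which led to \eqref{eq:main}. It does not change when a constant is added to $g$, and it holds for $-g$ with another form $s$. The choice of $m$, $b$ and $Z$ made in the proof of Theorem~\ref{thm1} finishes the argument.
\end{proof}

\begin{remark}
The dynamics enters only through the estimates \eqref{eq:CS} and \eqref{eq:B} and the bound $\deg F_m\le Cq^m$. Both theorems therefore hold for any sequence of morphisms $a_m\colon U\to\PP^N$ with these three properties and with $V>0$, the measures $\mu_v$ being defined by Lemma~\ref{lem:measure}. We make no claim about arbitrary nef adelic line bundles, whose definition includes no rate of approximation by models.
\end{remark}

\section{Postcritically finite maps and Galois orbits: proof of Corollaries~\ref{cor:pcf} and~\ref{cor:galois}}

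\begin{proof}[Proof of Corollary~\ref{cor:pcf}]
Put $n=2d-2=\dim\cM_d$, so that $2n+3=4d-1$. In the space of rational maps of degree $d$, choose an integral subvariety $U$ of dimension $n$, defined over $\Q$, which dominates $\cM_d$. Let $X$ be a projective compactification of $U$ on which the map to $\cM_d$ extends to a morphism $\pi\colon X\to\overline\cM_d$. Taking a Segre embedding of its graph, we may assume that any function $g\circ\pi$ extends to the ambient space of $X$ with $\mathcal C^2$ norm at most $C\|g\|_{\mathcal C^2}$.

Identify $\PP^n$ with the space of effective divisors of degree $n$ on $\PP^1$. The rational map attached to $x\in U$ acts on these divisors by push-forward. This defines an endomorphism $f_x$ of $\PP^n$ of degree $d$. Let $a(x)$ be the critical divisor. The quotient map $(\PP^1)^n\to\PP^n$ pulls $\cO(1)$ back to $\cO(1,\dots,1)$. It follows that $\hh=h_{\rm crit}\circ\pi$, and that $T$ is the sum of the activity currents of the critical points, which is the bifurcation current \cite{DeM}. The measure $\mu_{\rm bif}$ is non-zero and does not charge analytic subsets \cite{BB}. Hence $(f,a)$ is non-degenerate and $\pi_*\mu_\infty=\mu_{\rm bif}$.

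There is a fixed hypersurface of $\overline\cM_d$ outside which $\pi$ is finite and each point $x$ has a preimage $x'\in U$. We then have $\pi_*\delta_{x',\infty}=\delta_{x,\infty}$. If $Z\subset X$ is a hypersurface, then $\pi(Z)$ lies in the union of this fixed hypersurface and of one of degree at most $C\deg Z$. It remains to apply Theorem~\ref{thm1} to $g\circ\pi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:galois}]
Choose concentric coordinate balls $B'\Subset B$ in the smooth locus of $U(\C)$ such that $\mu_\infty(B')>0$, and such that $T$ has an $\alpha$-H\"older potential on $B$ for some $\alpha>0$. By the Chern--Levine--Nirenberg inequality, a ball of small radius $r$ centered in $B'$ has $\mu_\infty$-mass at most $Cr^{n\alpha}$.

Cover $B'$ by at most $Cr^{-2n}$ balls of radius $r/2$ centered in $B'$, in such a way that the doubled balls have bounded overlap. Choose smooth functions $0\le g_j\le1$ on $\PP^M(\C)$ with $\|g_j\|_{\mathcal C^2}\le Cr^{-2}$, whose restrictions to $X(\C)$ equal $1$ on these balls and are supported in the doubled ones.

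A Galois orbit with at most $D$ points meets at most $CD$ of the doubled balls. Their total mass is at most $CDr^{n\alpha}$. This is less than $\mu_\infty(B')/2$ if we take $r=cD^{-1/(n\alpha)}$ with $c>0$ small. So for each $x$ of degree at most $D$ there is an index $j$ with
$$
\int g_j\,d\delta_{x,\infty}=0\qquad\text{and}\qquad\int g_j\,d\mu_\infty\ge r^{2n}/C .
$$
Apply Theorem~\ref{thm1} to all the functions $g_j$ with $\eps=c'r^{2n+2}$, where $c'>0$ is small. If $\hh(x)\le\eps^2$, the displayed relations force $x$ to lie on one of the exceptional hypersurfaces. Their union has degree at most $Cr^{-2n}\eps^{-(2n+3)}$. As both this degree and $\eps^{-2}$ are bounded by a power of $D$, the first assertion follows.

For the second one we use the pair constructed in the proof of Corollary~\ref{cor:pcf}. Outside a fixed hypersurface, a postcritically finite class of degree at most $D$ lifts to a point of $U$ of height zero and of degree at most $D\deg\pi$. We apply the first assertion to these lifts and take the image under $\pi$.
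\end{proof}

\end{document}
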